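\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\square$\vspace{3mm}}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\Ad}{{\rm Ad}\,}
\newcommand{\al}{\alpha}

\title{An automorphism of a UHF algebra\\ without invariant subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an automorphism $\al$ of the universal UHF algebra $\Q$ such that $(0)$, $\C1$ and $\Q$ are the only closed subalgebras, self-adjoint or not, which are invariant under a non-zero power of $\al$. Thus the orbit of any non-scalar element generates $\Q$ as a Banach algebra. Every automorphism of $\Q$ with the Rohlin property acquires this property after an arbitrarily small inner perturbation.
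\end{abstract}

\section{Introduction}

Let $\al$ be an automorphism of a unital $C^*$-algebra $A$. A subset $B$ of $A$ is {\em invariant} if $\al(B)=B$, and we call $\al$ {\em prime} if $(0)$, $\C1$ and $A$ are its only invariant $C^*$-subalgebras. For $A=C(X)$ this means a minimal homeomorphism without proper factors. Such homeomorphisms were found by Furstenberg, Keynes and Shapiro \cite{FKS}, and their measurable counterparts are a classical subject \cite{Orn,Rud}.

A simple non-commutative $C^*$-algebra has far more subalgebras to avoid, but it also has many automorphisms. The asymptotically inner ones act transitively on the pure states; this is due to Powers \cite{Pow} for UHF algebras, to Kishimoto and Sakai \cite{KS} for separable simple nuclear algebras, and to Kishimoto, Ozawa and Sakai \cite{KOS} without nuclearity. One would like to know how much of this homogeneity can be realized by a single dynamical system. The powers of one automorphism cannot be transitive on the pure states, and the natural substitute is that they leave no subsystem invariant. We shall show that this can happen, in the strongest form, on the universal UHF algebra $\Q=\bigotimes_nM_n$: there is an automorphism $\al$ such that no non-zero power of $\al$ has a non-trivial invariant {\em closed subalgebra}, self-adjoint or not (Theorem \ref{main}). The same proof applies to the $\sigma$-weakly closed subalgebras of the hyperfinite II$_1$ factor $\R=\pi_\tau(\Q)''$. By the classification of automorphisms with the Rohlin property, each of these is a norm limit of such examples (Corollary \ref{cor}).

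We know of no earlier prime automorphism of a non-commutative $C^*$-algebra. The notions of minimality studied in \cite{Av,LP,BS} do not exclude all invariant subalgebras; compare the commutative case. The closest results concern large groups. Suzuki \cite{Suz} obtained actions of the free group of infinite rank on separable purely infinite simple $C^*$-algebras with no non-trivial invariant closed self-adjoint subspace. For various groups $G$, among them locally finite ones, the von Neumann subalgebras of $L(G)$ invariant under all conjugations by $G$ are known to come from normal subgroups \cite{AJ,JZ}. In these works one can average over a rich non-commutative group of automorphisms, which is not available for $\Z$.

The difficulty is that {\em every} non-scalar element must generate, however slowly it is approximated by finite-dimensional subalgebras. Hence one needs polynomials in the translates of an element whose degrees and Lipschitz constants do not depend on the stage of approximation. We present $\Q$ as a twisted group algebra of a locally finite group, in such a way that polynomials of this kind isolate single Fourier coefficients. In section 2 we state what is needed as Lemma \ref{key} and deduce the theorem. In section 3 we prove the lemma, by embedding a finite segment of a spin chain into a new chain at many widely separated places and repeating this indefinitely.

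Three older ideas are used. Sparse placement, which makes two translates interact at one prescribed place only, comes from the embedding theorems of B.~H. and H.~Neumann \cite{NN} and P.~Hall \cite{Hall}. Recording a word by the path it traces is the idea of the Magnus embedding. Removing unwanted Fourier coefficients by averages goes back to Powers \cite{Pow2}; our groups are amenable, and Weyl commutation relations take the place of freeness. The method is tied to $\Q$, and we do not obtain the result for other simple nuclear $C^*$-algebras.

\section{Invariant subalgebras}

By a {\em $\T$-group} we mean a group $G$ containing the circle $\T$ as a central subgroup. We write $\bar G=G/\T$ and $\bar g$ for the class of $g$. The elements of $\T$ are called scalar, and the {\em order} of $g$ means the order of $\bar g$. A {\em symmetry} is a non-scalar $g\in G$ with $g^2=1$. An embedding of $\T$-groups is an injective homomorphism which is the identity on $\T$.

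We say that $G$ is of {\em finite type} if $\bar G$ is finite. In this case $C^*(G)$ denotes the twisted group algebra, i.e., the linear span of $G$ with $\T$ identified with the scalars of modulus one. It has a faithful tracial state $\tau$ which vanishes on the non-scalar elements of $G$, and any transversal of $\T$ in $G$ is an orthonormal basis for $\|x\|_2=\tau(x^*x)^{1/2}$. Embeddings of $\T$-groups induce unital $\tau$-preserving embeddings of these algebras.

The construction is summarized in the following lemma, to be proved in section 3.

\begin{lem}\label{key}
There are $\T$-groups $G_1\subset G_2\subset\cdots$ of finite type and an automorphism $\al$ of $\Gamma=\bigcup_nG_n$, fixing $\T$ pointwise, with the following properties. We set $A_n=C^*(G_n)$ and extend $\al$ to the inductive limit $A$ of $(A_n)$.
\begin{enumerate}
\item[\rm(1)] $A\cong\Q$, and $\al^j(g)\notin\T g$ for $j\neq0$ and non-scalar $g\in\Gamma$.
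\item[\rm(2)] If $k\geq1$ and $H$ is a subgroup of $\Gamma$ with $\T\subset H=\al^k(H)$, then $H=\T$ or $H=\Gamma$.
\item[\rm(3)] For each non-scalar $g\in G_n$, of order $r$, there are an $s\in n!\Z$ and a symmetry $c\in G_{n+1}$ such that:
\begin{enumerate}
\item[\rm(a)] If $a\in A_n$, then $(a\al^s(a))^r\in A_{n+1}$ and
$$\big|\tau\big(c\,(a\al^s(a))^r\big)\big|=|\tau(g^*a)|^{2r}.$$
\item[\rm(b)] For each symmetry $z\in G_{n+1}$ there is a non-empty finite set $\Lambda\subset n!\Z$ such that, for all $e,b\in A_{n+1}$ with $\tau(e)=\tau(b)=0$,
$$\Big\|\frac1{|\Lambda|}\sum_{t\in\Lambda}\al^t(e)\,b\,\al^t(e)-\sum_{j\in\Z}\tau(\al^j(c)e)^2\,\tau(\al^j(z)b)\,\al^j(z)\Big\|\leq\frac{\|e\|_2^2\|b\|_2}{n}.$$
\end{enumerate}
\end{enumerate}
\end{lem}

By (1) the elements $\al^j(z)$ are orthonormal, so the last sum has only finitely many non-zero terms. What matters in (a) is that the exponent $r$ depends on $g$ and not on $n$. We identify $A$ with $\Q$, and we also write $\al$ for the normal extension to $\R=\pi_\tau(\Q)''$.

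\begin{lem}\label{isolate}
Let $k\geq1$, and let $B$ be either a norm closed subalgebra of $\Q$ or a $\sigma$-weakly closed subalgebra of $\R$. If $\al^k(B)=B$ and $\C1\subsetneq B$, then $B$ contains a symmetry of $\Gamma$.
\end{lem}
\begin{pf}
Let $\|\cdot\|_\sharp$ be the operator norm in the first case and $\|\cdot\|_2$ in the second. In either case $\|xyz\|_\sharp\leq\|x\|\|y\|_\sharp\|z\|$, and $B$ is closed under $\|\cdot\|_\sharp$-limits of sequences bounded in the operator norm. If $E_n$ is the $\tau$-preserving conditional expectation onto $A_n$, then $\|E_n(x)-x\|_\sharp\to0$ for each $x$ in the ambient algebra. Set $B_0=B\cap\ker\tau$.

Choose a non-scalar $a\in B$ with $\|a\|\leq1$ and a non-scalar $g\in\Gamma$ with $\eta=|\tau(g^*a)|>0$. Let $r$ be the order of $g$. For $n\geq k$ with $g\in G_n$, let $s_n$ and $c_n$ be given by \ref{key}(3), and set $a_n=E_n(a)$. Let $e_n$ and $e_n'$ be obtained from
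$$(a_n\al^{s_n}(a_n))^r\quad\mbox{and}\quad(a\al^{s_n}(a))^r$$
by subtracting their traces. Then $e_n\in A_{n+1}$, and $e_n'\in B_0$ since $k$ divides $s_n$. Both have norm at most $2$, $\|e_n\|_2\leq1$, and
\begin{equation}\label{en}
|\tau(c_ne_n)|=\eta^{2r},\qquad\|e_n-e_n'\|_\sharp\leq4r\|a-a_n\|_\sharp\to0.
\end{equation}
Set $w_n(j)=\tau(\al^j(c_n)e_n)^2$. Bessel's inequality gives $\sum_j|w_n(j)|\leq1$, and $|w_n(0)|=\eta^{4r}$. Passing to a subsequence we may assume that $w_n$ converges pointwise to some $w\in\ell^1(\Z)$, with $\|w\|_1\leq1$ and $w(0)\neq0$.

Let $z\in\Gamma$ be any symmetry. For $f\in\ell^1(\Z)$ define
$$P_f(b)=\sum_jf(j)\,\tau(\al^j(z)b)\,\al^j(z).$$
Then $\|P_f(b)\|\leq\|f\|_1\|b\|_2$ and $P_fP_{f'}=P_{ff'}$, where $ff'$ is the pointwise product. We claim that $P_w(B_0)\subset B_0$. For large $n$ let $\Lambda_n$ be given by \ref{key}(3b) for $c_n$ and $z$, set
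$$\Phi_n(b)=\frac1{|\Lambda_n|}\sum_{t\in\Lambda_n}\al^t(e_n)\,b\,\al^t(e_n),$$
and define $\Phi_n'$ in the same way with $e_n'$. By (3b), $\Phi_n(b)\to P_w(b)$ in norm for $b\in\bigcup_mA_m$ with $\tau(b)=0$. Since $\|\Phi_n(b)\|_\sharp\leq4\|b\|_\sharp$, it follows that $\|\Phi_n(b)-P_w(b)\|_\sharp\to0$ for every $b$ of trace zero. Moreover
$$\|\Phi_n(b)-\Phi_n'(b)\|_\sharp\leq4\|b\|\,\|e_n-e_n'\|_\sharp\to0.$$
If $b\in B_0$, then $\Phi_n'(b)\in B$ and $\|\Phi_n'(b)\|\leq4\|b\|$. This proves the claim.

The set ${\mathcal J}$ of $f\in\ell^1(\Z)$ with $P_f(B_0)\subset B_0$ is a closed subalgebra for the pointwise product. The function $w$ does not depend on $z$. Applying the claim to the symmetries $\al^i(z)$, we see that ${\mathcal J}$ contains all translates of $w$. Let $\lambda$ be a value of $w$ of maximal modulus and $F=\{j\mid w(j)=\lambda\}$, a non-empty finite set. The function $(w/\lambda+w^2/\lambda^2)/2$ equals $1$ on $F$ and has modulus less than $1$ elsewhere, so its powers converge in $\ell^1(\Z)$ to $1_F$. Hence all translates of $1_F$ belong to ${\mathcal J}$, and so does
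$$1_{F-\max F}\cdot1_{F-\min F}=1_{\{0\}}.$$
We have shown that $\tau(zb)z\in B$ for every $b\in B_0$ and every symmetry $z\in\Gamma$. By (\ref{en}), $\tau(c_ne_n')\neq0$ for large $n$. Taking $z=c_n$ and $b=e_n'$ we obtain $c_n\in B$.
\end{pf}

\begin{theo}\label{main}
There is an automorphism $\al$ of the universal UHF algebra $\Q$ such that, for every integer $k\neq0$:
\begin{enumerate}
\item[\rm(i)] the only norm closed subalgebras of $\Q$ invariant under $\al^k$ are $(0)$, $\C1$ and $\Q$;
\item[\rm(ii)] the only $\sigma$-weakly closed subalgebras of $\R$ invariant under $\al^k$ are $(0)$, $\C1$ and $\R$.
\end{enumerate}
The subalgebras are not assumed to be self-adjoint or unital.
\end{theo}
\begin{pf}
Let $\al$ be as in Lemma \ref{key}. We may suppose that $k\geq1$. Let $B$ be an invariant subalgebra as in (i) or (ii) with $B\not\subset\C1$, and set $B_1=B+\C1$. Each element of $\Gamma$ has a positive power in $\T$, so $H=B_1\cap\Gamma$ is a subgroup. It contains $\T$, is invariant under $\al^k$, and differs from $\T$ by Lemma \ref{isolate}. Hence $H=\Gamma$ by \ref{key}(2), and $B_1$ is the whole algebra. Finally $B$ is an ideal of codimension at most one in $B_1$. As neither $\Q$ nor $\R$ has a character, $B=B_1$.
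\end{pf}

To see how common such automorphisms are we use three known results. An automorphism of a UHF algebra has the Rohlin property if and only if none of its non-zero powers is inner on $\R$ \cite{Kis}. If two automorphisms $\beta,\gamma$ of a unital AF algebra have the Rohlin property and agree on $K_0$, then for any $\epsilon>0$ there is a unitary $u$ with $\|u-1\|<\epsilon$ such that $\Ad u\circ\beta$ is conjugate to $\gamma$ \cite{EK}. Two automorphisms of $\R$ all of whose non-zero powers are outer are conjugate up to an inner automorphism \cite{Con}.

\begin{cor}\label{cor}
An automorphism $\beta$ of $\Q$ has the Rohlin property if and only if for any $\epsilon>0$ there is a unitary $u\in\Q$ such that $\|u-1\|<\epsilon$ and $\Ad u\circ\beta$ satisfies {\rm(i)} and {\rm(ii)} for all $k\neq0$. The automorphisms satisfying these conditions are dense in ${\rm Aut}(\Q)$ for the point-norm topology. An automorphism of $\R$ has an inner perturbation satisfying {\rm(ii)} for all $k\neq0$ if and only if all its non-zero powers are outer.
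\end{cor}
\begin{pf}
An inner automorphism $\Ad v$ of $\R$ leaves invariant any maximal abelian $*$-subalgebra containing $v$. Hence (ii) implies that the $k$th power of the automorphism, and of any inner perturbation of it, is outer on $\R$. In particular $\al$ has the Rohlin property. Both equivalences now follow from the quoted results, since every automorphism of $\Q$ is trivial on $K_0$. All automorphisms of $\Q$ are approximately inner, so the automorphisms $\Ad v\circ\al$ with $v\in\Q$ are dense. They have the Rohlin property, and the density assertion follows.
\end{pf}

\begin{rem}
By (i), for any non-scalar $a\in\Q$ the polynomials in $\al^j(a)$, $j\in\Z$, are dense in $\Q$; no adjoints are needed. Every $\al$-invariant state is faithful, because its left kernel is an invariant subalgebra. An automorphism which commutes with $\al$ and fixes one non-scalar element is the identity.
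\end{rem}

\begin{rem}
Subalgebras cannot be replaced by subspaces in the theorem, as $\ker\tau$ shows. Nor can $\al(B)=B$ be weakened to $\al(B)\subset B$ for our $\al$. Indeed, let $B$ be the $C^*$-algebra generated by $\al^j(g)$, $j\geq0$, for a non-scalar $g\in\Gamma$. If $\al^{-1}(g)\in B$, then the class of $\al^{-1}(g)$ lies in the finite subgroup of $\bar\Gamma$ generated by the classes of $g,\ldots,\al^m(g)$ for some $m$. This subgroup is then invariant, contrary to \ref{key}(1).
\end{rem}

\section{Proof of Lemma \ref{key}}

We begin with two independent facts. The first supplies the groups which will sit at the sites of our chains.

\begin{lem}\label{simple}
Any $\T$-group $M$ of finite type embeds in a $\T$-group $S$ such that $\bar S$ is a finite non-abelian simple group, and such that for each $x\in M$, of order $r$, there is a $u\in S$ with $uxu^{-1}=\zeta x$ for a primitive $r$th root of unity $\zeta$.
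\end{lem}
\begin{pf}
Let $m=|\bar M|$, and let $M_0$ consist of the elements of $M$ whose left multiplication on $C^*(M)$ has determinant $1$. Then $M_0$ is a finite group, $\T M_0=M$, and $M_0\cap\T$ is the group $\mu$ of $m$th roots of unity. Choose a prime $q\equiv1\bmod m$ and an injective homomorphism $\kappa:\mu\to\F_q^\times$. Let $\rho$ be the representation of $M_0$ over $\F_q$ induced from $\kappa$. It is monomial, and $\mu$ acts by the scalars $\kappa$. An element $x\in M_0$ of order $r$ modulo $\mu$ permutes the coordinate lines in cycles of length $r$; in particular $\rho(x)$ is not scalar if $x\notin\mu$. If $\zeta\in\mu$ is a primitive $r$th root of unity, the diagonal matrix $u$ with entries $1,\kappa(\zeta),\ldots,\kappa(\zeta)^{r-1}$ along each cycle satisfies $u\rho(x)u^{-1}=\kappa(\zeta)\rho(x)$.

On taking the direct sum of $3(q-1)$ copies, all these matrices lie in $SL_d(\F_q)$, where $d=3(q-1)m$. Extend $\kappa^{-1}$ to a character $\nu$ of the center $Z$ of $SL_d(\F_q)$, and set
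$$S=(SL_d(\F_q)\times\T)/\{(y,\nu(y)^{-1})\mid y\in Z\}.$$
Then $\bar S=PSL_d(\F_q)$ is simple and non-abelian, and $\lambda x\mapsto(\rho(x),\lambda)$, for $\lambda\in\T$ and $x\in M_0$, is the required embedding.
\end{pf}

For a prime $q$ and $t\in\F_q$ we write $\chi(t)=e^{2\pi it/q}$.

\begin{lem}\label{weyl}
Let $q$ be an odd prime and $N$ an integer not divisible by $q$. Let $V_v$ and $Z_v$, $v\in\F_q^2$, be unitaries in a $C^*$-algebra such that
$$V_vV_{v'}=\chi(N\det(v,v'))V_{v+v'},$$
and such that each $Z_v$ commutes with all $Z_{v'}$ and $V_{v'}$. Then $\|q^{-2}\sum_vZ_vV_v\|\leq q^{-1/2}$.
\end{lem}
\begin{pf}
Since $V_vV_{v'}V_v^*=\chi(2N\det(v,v'))V_{v'}$, the $V_v$ span a copy of $M_q$ and are orthonormal for its normalized trace. In an irreducible representation of the algebra generated by all the given unitaries, the $Z_v$ are scalars $\lambda_v\in\T$. The norm of $\sum_v\lambda_vV_v\in M_q$ is at most its Hilbert--Schmidt norm, which is $q^{3/2}$.
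\end{pf}

Let $S$ be a $\T$-group of finite type. For $x\in S$ and $i\in\Z$ let $[x]_i$ be the copy of $x$ at the site $i$ of the chain $\bigotimes_\Z C^*(S)$. For an interval $I\subset\Z$ let $S^I$ be the $\T$-group generated by the $[x]_i$ with $i\in I$. If $g\in S^\Z$, then $\bar g$ is a finitely supported function $i\mapsto g(i)\in\bar S$. We call its values the {\em entries} of $g$ and its support the support of $g$. The shift is given by $\sigma([x]_i)=[x]_{i+1}$.

We shall have $G_n=S_n^{[-\ell_n,\ell_n]}$ with $\bar S_n$ simple and non-abelian, starting with $\ell_1=1$ and with $S_1$ the product of $\T$ and the alternating group of degree five. Suppose that $S=S_n$ and $\ell=\ell_n$ have been defined, and set
$$I=[-\ell,\ell],\quad J'=[-3\ell,3\ell],\quad J=[-5\ell,5\ell],\quad K=\bar S^J.$$
Thus $\bar G_n=\bar S^I$ is a subgroup of the finite group $K$. We need two kinds of auxiliary groups.

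\medskip
\noindent{\em The group $L$.} Let $U$ be the vector space over $\F_2$ with basis $\delta(x,y)$, $(x,y)\in K\times K$, and let $L=U\rtimes(K\times K)$, the action being by left translation. Define injective homomorphisms $\varphi,\varphi':K\to L$ by
$$\varphi(h)=(h,1),\qquad\varphi'(y)=\delta(1,1)\cdot(1,y)\cdot\delta(1,1).$$
If $H_j=h_1\cdots h_j$, $Y_j=y_1\cdots y_j$ and $Y_0=1$, then
\begin{equation}\label{path}
\varphi(h_1)\varphi'(y_1)\cdots\varphi(h_r)\varphi'(y_r)=\Big(\sum_{j=1}^r\big(\delta(H_j,Y_{j-1})+\delta(H_j,Y_j)\big)\Big)\cdot(H_r,Y_r).
\end{equation}
In particular $\varphi(h)$ and $\varphi'(y)$ do not commute if $h\neq1$ and $y\neq1$: their commutator is the sum of four distinct basis vectors.

\medskip
\noindent{\em The groups $M(c,z)$.} Let $c,z\in G_n$ be symmetries such that the entries of $c$ commute with each other. The translates $\sigma^j(\bar c)$ are then commuting involutions. A product of distinct translates has the same leftmost entry as its leftmost factor and the same rightmost entry as its rightmost factor. Hence the translates are independent over $\F_2$, and if such a product is supported in an interval, so is each factor.

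Let $D_1\subset K$ be generated by the translates $\sigma^j(\bar c)$ supported in $J$, let $D_0$ be generated by those among them with $j\neq0$, and let $C=\{1,\bar z\}$. The group $K\times K$ acts by left translation on the disjoint union
$$\Omega=K\ \sqcup\ (K/D_1\times K)\ \sqcup\ (K/D_0\times K/C),$$
where it acts on the first part through its first factor. Let $f$ be the indicator function of the set consisting of the three base points.

Fix a prime $q>n^2|\bar G_n|^3$. Since $|\bar G_n|\geq60^{2\ell+1}$, we also have $q>48(12\ell+1)$. Let $W$ be the $\T$-group of elements $\lambda W(\xi)$, with $\lambda\in\T$ and $\xi\in\F_q^\Omega\otimes\F_q^2$, where
$$W(\xi)W(\xi')=\chi(\langle\xi,\xi'\rangle)W(\xi+\xi'),\qquad\langle f_1\otimes v_1,f_2\otimes v_2\rangle=\det(v_1,v_2)\sum_{\omega\in\Omega}f_1(\omega)f_2(\omega).$$
Set $M(c,z)=W\rtimes(K\times K)$; it depends only on $\bar c$ and $\bar z$. We define homomorphisms of $K$ into $M(c,z)$ by
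$$\psi(y)=(1,y|_{J'}),\qquad\theta_v(h)=W(f\otimes v)\,(h,1)\,W(f\otimes v)^{-1}\quad(v\in\F_q^2),$$
where $y|_{J'}$ is $y$ with its entries outside $J'$ replaced by $1$. These $q^2+1$ homomorphisms are distinct. For fixed $v$ the map $f_1\mapsto W(f_1\otimes v)$ is a homomorphism, because $\det(v,v)=0$.

\medskip
\noindent{\em The inductive step.} Let $S'=S_{n+1}$ be obtained by applying Lemma \ref{simple} to the central product over $\T$ of $S$, $\T\times L$, $\T\times\Z/(n+1)\Z$, and the finitely many groups $M(c,z)$. We regard all of these as subgroups of $S'$. The set $\Theta$ of {\em all} homomorphisms $K\to S'$ is finite, since $S'$ has only finitely many elements $x$ with $x^{|K|}=1$.

Choose distinct integers $p_*$ and $p(\theta,\rho)$, for $\theta\in\Theta$ and $\rho\in\Z/n!\Z$, such that $p(\theta,\rho)\equiv\rho\bmod n!$, $p_*$ is the smallest of them, and the set $P$ of these integers satisfies
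\begin{equation}\label{sparse}
|(p_1-p_2)-(p_3-p_4)|\leq20\ell\ \Longrightarrow\ (p_1,p_3)=(p_2,p_4)\ \mbox{ or }\ (p_1,p_2)=(p_3,p_4)
\end{equation}
for all $p_1,\ldots,p_4\in P$. It suffices to choose the $j$th of them in $[4^jN,4^jN+n!)$ for a large $N$. In particular distinct points of $P$ are more than $20\ell$ apart.

For $g\in G_n$ and $i\in\Z$ let $g^{(i)}\in K$ be the restriction of $\sigma^{-i}(\bar g)$ to $J$. It is trivial for $|i|>6\ell$, and $g^{(0)}=\bar g$. Define homomorphisms $\iota_p:G_n\to(S')^\Z$, $p\in P$, by
$$\iota_{p_*}(g)=\sigma^{p_*}(g),\qquad\iota_p(g)=\prod_{|i|\leq6\ell}[\theta(g^{(i)})]_{p+i}\quad\mbox{for }p=p(\theta,\rho).$$
We call $\iota_p(g)$ the {\em piece} of $g$ at $p$. It lives on the block $p+[-6\ell,6\ell]$, and these blocks are disjoint. The map $\iota_{p_*}$ is an embedding of $\T$-groups and the other $\iota_p$ are trivial on $\T$. Hence $\iota=\prod_{p\in P}\iota_p$ is an embedding of $\T$-groups, and
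\begin{equation}\label{equiv}
\iota(\sigma(g))=\sigma(\iota(g))\quad\mbox{if $g$ and $\sigma(g)$ belong to $G_n$.}
\end{equation}
Choose $m=m_n$ such that $[-m,m]$ contains all the blocks, and set $\ell_{n+1}=3m$. We regard $G_n$ as a subgroup of $G_{n+1}$ through $\iota=\iota_n$. This completes the inductive step.

\medskip
By (\ref{equiv}), the maps $\sigma\iota_n:G_n\to G_{n+1}$ are compatible, and so are the maps $\sigma^{-1}\iota_n$. They define an automorphism $\al$ of $\Gamma=\bigcup_nG_n$ and its inverse.

\begin{lem}\label{shift}
Let $g\in G_n$ and $j\in\Z$, and let $\sigma$ be the shift of $S_n^\Z$. Then $\al^j(g)\in G_n$ if and only if $\sigma^j(g)\in G_n$, in which case the two are equal. In particular $\al^t(g)=\sigma^t(\iota_n(g))$ for $|t|\leq2m_n$.
\end{lem}
\begin{pf}
We may suppose that $g$ is not scalar. If $\sigma^j(g)\in G_n$, all intermediate shifts lie in $G_n$, and (\ref{equiv}) gives $\al^j(g)=\sigma^j(g)$. Applied in $G_{n+1}$, this proves the last assertion.

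Conversely let $\al^j(g)=g'\in G_n$. Since $m_N\to\infty$, the images of $g$ and $g'$ in $G_N$ differ by $\sigma^j$ when $N$ is large. To descend to $G_n$ it suffices to show, at each stage, that $\sigma^j(\iota(\bar g))=\iota(\bar g')$ implies $\sigma^j(\bar g)=\bar g'$. As $p_*=\min P$, the leftmost point of the support of $\iota(g)$ lies in the piece at $p_*$, and likewise for $g'$. Hence $|j|\leq2\ell$, and restriction to $p_*+[-3\ell,3\ell]$ gives the assertion.
\end{pf}

\noindent{\em Proof of \ref{key}(1).} If $\al^j(g)\in\T g$ with $g$ non-scalar, then $\sigma^j(\bar g)=\bar g$ by Lemma \ref{shift}, so $j=0$.

A non-scalar $g\in G_n$ has a non-trivial entry in its piece at $p_*$. By Lemma \ref{simple}, conjugation by a suitable element at that site multiplies $g$ by a scalar different from $1$. Hence every tracial state of $A_{n+1}$ restricts to $\tau$ on $A_n$. The multiplicity vectors of $A_n$ in the simple summands of $A_{n+1}$ are therefore proportional, and so are integer multiples of one integer vector. This means that the inclusion $A_n\subset A_{n+1}$ factors unitally through a full matrix algebra. Thus $A$ is a UHF algebra.

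Let $x$ generate $\Z/(n+1)\Z\subset S_{n+1}$. The corresponding $u$ of Lemma \ref{simple} permutes the $n+1$ spectral projections of $x$ cyclically. So $A$ contains a unital copy of $M_{n+1}$ for every $n$, and $A\cong\Q$. \hfill$\square$

\medskip
In the remaining proofs we use the notation of the step from $G_n$ to $G_{n+1}$, and compute $\al^t$ by Lemma \ref{shift}. All shifts that we apply to $\iota(G_n)$ satisfy $|t|\leq2m$. We record a consequence of (\ref{sparse}):
\begin{quote}
$(*)$\quad If $p\neq p'$ are in $P$ and $|t-(p-p')|\leq2\ell$, then the block at $p_1$ meets the $t$-translate of the block at $p_2$ only if $p_1=p$ and $p_2=p'$.
\end{quote}

\noindent{\em Proof of \ref{key}(2).} Suppose that $H$ contains a non-scalar $g$, and take any $n\geq k$ with $g\in G_n$. Let $i_-$ and $i_+$ be the extreme points of the support of $g$ in $I$. Let $\theta,\theta'\in\Theta$ be obtained by restricting an element of $K$ to the site $0$ and then applying $\varphi$ and $\varphi'$. They factor through $\bar S$, and we regard them also as maps on $\bar S$. The piece of $g$ at $p=p(\theta,\rho)$ is $\prod_j[\theta(g(j))]_{p+j}$, and similarly for $\theta'$.

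Fix $i\in[-m,m]$ and set $N_i=\{x\in S'\mid[x]_i\in H\}$, a subgroup containing $\T$. Choose $p=p(\theta,\rho)$ and $p'=p(\theta',\rho')$ with
$$p+i_+\equiv p'+i_-\equiv i\bmod k,$$
and set $t=(p+i_+)-(p'+i_-)\in k\Z$. By $(*)$ the supports of $\iota(g)$ and $\al^t(g)$ meet only at $p+i_+$. Their entries there are $\theta(g(i_+))$ and $\theta'(g(i_-))$, which do not commute in $L$, and $L\cap\T=\{1\}$. So their commutator is a non-scalar element of $H$ living at the single site $p+i_+$. Shifting it by a multiple of $k$ we get $N_i\neq\T$.

For $x\in S'$ the homomorphism $x\theta(\cdot)x^{-1}$ also belongs to $\Theta$. Choose the residue $\rho''$ such that $p''=p(x\theta x^{-1},\rho'')$ satisfies $p''+i_+\equiv i\bmod k$. Then $\al^{i-p''-i_+}(g)$ belongs to $H$, and its entry at $i$ is the class of $x\theta(g(i_+))x^{-1}$. Hence this class normalizes $N_i/\T$. As $x$ varies, these classes generate the simple group $\bar S'$. Thus $N_i/\T$ is a non-trivial normal subgroup, and $N_i=S'$.

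It follows that $H\supset(S')^{[-m,m]}\supset\iota(G_n)$. Since $n$ was arbitrarily large, $H=\Gamma$. \hfill$\square$

\begin{lem}\label{letter}
Let $g\in G_n$ be non-scalar, of order $r$. There are an $s\in n!\Z$ and a symmetry $c\in G_{n+1}$ with commuting entries for which {\rm\ref{key}(3a)} holds.
\end{lem}
\begin{pf}
Let $p=p(\varphi,0)$, $p'=p(\varphi',0)$ and $s=p-p'$. Expand $a\in A_n$ in a transversal of $\T$ in $G_n$ containing $g$. Then $(a\al^s(a))^r$ is a linear combination of the words
$$h_1\al^s(y_1)\cdots h_r\al^s(y_r)\in G_{n+1},$$
with $h_j,y_j$ in the transversal. By $(*)$, the pieces of the $h_j$ meet those of the $\al^s(y_j)$ only on the block at $p$. At the site $p+i$ of this block the word has the value (\ref{path}), formed with $h_j^{(i)}$ and $y_j^{(i)}$.

Suppose first that all $h_j$ and $y_j$ equal $g$. Since $g^r$ is scalar, the word is trivial modulo $\T$ off the block at $p$, and on this block its values lie in $U$. At the site $p$ its value is the sum of the basis vectors attached to the $2r$ distinct points of
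$$X=\{(\bar g^j,\bar g^{j-1}),\ (\bar g^j,\bar g^j)\mid1\leq j\leq r\}.$$
So the word is a scalar multiple of a symmetry $c$ with entries in the abelian group $U$.

We show that no other word lies in $\T c$. If a word does, comparison at the site $p$ gives $H_r=Y_r=1$, and shows that the $2r$ points
$$(H_1,1),\ (H_1,Y_1),\ (H_2,Y_1),\ \ldots,\ (H_r,Y_r)$$
are distinct and make up $X$. Each row or column of $K\times K$ which meets $X$ meets it in exactly two points. The last point of the list is $(1,1)$, so the first is $(\bar g,1)$. Each later point shares alternately the first and the second coordinate with its predecessor, and is therefore determined by it. Thus $H_j=Y_j=\bar g^j$, and all $h_j$ and $y_j$ equal $g$. Hence the coefficient of $c$ has modulus $|\tau(g^*a)|^{2r}$.
\end{pf}

The following lemma, applied with $n+1$ in place of $n$ to the symmetry $c$ just obtained, gives \ref{key}(3b).

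\begin{lem}\label{filter}
Let $c,z\in G_n$ be symmetries, where $c$ has commuting entries. There is a non-empty finite set $\Lambda\subset n!\Z$ such that the inequality in {\rm\ref{key}(3b)} holds for all $e,b\in A_n$ with $\tau(e)=\tau(b)=0$.
\end{lem}
\begin{pf}
Let $\psi$ and $\theta_v$ be the homomorphisms into $M(c,z)\subset S'$ defined above, and set
$$p=p(\psi,0),\quad p_v=p(\theta_v,0),\quad t_v=p-p_v,\quad\Lambda=\{t_v\mid v\in\F_q^2\}.$$
Choose a transversal of $\T$ in $G_n$ in which the elements of order two are symmetries. For non-scalar $h,y,h'$ in this transversal we examine the average over $v$ of
$$x_v=\al^{t_v}(h)\,y\,\al^{t_v}(h').$$
By $(*)$ we can write $x_v=Z_vX_vY$, where
\begin{eqnarray*}
Z_v&=&\sigma^{t_v}\Big(\prod_{p_1\neq p_v}\iota_{p_1}(hh')\Big),\qquad Y\ =\ \prod_{p_1\neq p}\iota_{p_1}(y),\\
X_v&=&\prod_{|i|\leq6\ell}\big[\theta_v(h^{(i)})\,\psi(y^{(i)})\,\theta_v(h'^{(i)})\big]_{p+i}.
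\end{eqnarray*}
The $Z_v$ live off the block at $p$, and by (\ref{sparse}) different $Z_v$ live on disjoint sets of sites. Write $\beta_i=(h^{(i)},1)$, $\beta_i'=(h'^{(i)},1)$ and $\gamma_i=\psi(y^{(i)})$. From the definition of $\theta_v$ we get $X_v=V_vX_0$, where
$$V_v=\prod_{|i|\leq6\ell}[W(f_i\otimes v)]_{p+i},\qquad f_i=f-\beta_if+\beta_i\gamma_if-\beta_i\gamma_i\beta_i'f.$$
Regard the $f_i$ as integer valued functions on $\Omega$, and let $N=\sum_{i,\omega}f_i(\omega)^2$. On each of the three parts of $\Omega$ the function $f_i$ is a signed sum of four point masses. Hence $0\leq N\leq48(12\ell+1)<q$. Since
$$V_vV_{v'}=\chi(N\det(v,v'))V_{v+v'},$$
Lemma \ref{weyl} gives
\begin{equation}\label{small}
\Big\|q^{-2}\sum_vx_v\Big\|\leq q^{-1/2}\quad\mbox{if }N\neq0.
\end{equation}

We claim that $N=0$ if and only if $h'=h$, $\bar h=\sigma^j(\bar c)$ and $\bar y=\sigma^j(\bar z)$ for some $j$. On the first part of $\Omega$ the function $f_0$ is the difference of the point masses at $1$ and at $\bar h\bar h'$. So $N=0$ forces $\bar h\bar h'=1$, which we now assume. Then $f_i=(1-\beta_i)(1-\gamma_i)f$. This vanishes if and only if both of the following hold:
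\begin{eqnarray}
h^{(i)}\in D_1&\mbox{or}&y^{(i)}|_{J'}=1,\label{c1}\\
h^{(i)}\in D_0&\mbox{or}&y^{(i)}|_{J'}\in C.\label{c2}
\end{eqnarray}

Suppose that these hold for all $i$. Since $\bar y\neq1$, (\ref{c1}) for $i=0$ shows that $\bar h=\prod_{j\in F}\sigma^j(\bar c)$ for a non-empty finite set $F$. Each factor is supported in $I$, so $|j|\leq2\ell$ for $j\in F$. For such $j$ both $\sigma^{-j}(\bar h)$ and $\sigma^{-j}(\bar y)$ are supported in $J'$. Thus $h^{(j)}=\sigma^{-j}(\bar h)$ has $\bar c$ as a factor and does not belong to $D_0$. By (\ref{c2}), $\sigma^{-j}(\bar y)=\bar z$. This equation determines $j$, so $F=\{j\}$. In particular $\bar h$ is an involution and $h'=h$.

Conversely let $\bar h=\sigma^j(\bar c)$ and $\bar y=\sigma^j(\bar z)$. If $y^{(i)}|_{J'}\neq1$, then $|i|\leq4\ell$, so that $\sigma^{-i}(\bar h)$ is supported in $J$. Hence $h^{(i)}=\sigma^{j-i}(\bar c)$ lies in $D_1$, and in $D_0$ unless $i=j$. For $i=j$ we have $y^{(j)}|_{J'}=\bar z$. So (\ref{c1}) and (\ref{c2}) hold for all $i$, and the claim is proved.

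When $N=0$ we have $hh'=h^2=1$, whence $Z_v=1$, $X_v=\iota_p(y)$ and $x_v=y$ for all $v$. By Lemma \ref{shift}, the triples with $N=0$ are exactly those with $h=h'=\pm\al^j(c)$ and $y=\pm\al^j(z)$, where $j$ is such that these elements lie in $G_n$. In the expansion of $|\Lambda|^{-1}\sum_{t\in\Lambda}\al^t(e)b\al^t(e)$ they contribute
$$\sum_{j\in\Z}\tau(\al^j(c)e)^2\,\tau(\al^j(z)b)\,\al^j(z),$$
the terms for all other $j$ being zero. The coefficients of any $x\in A_n$ have absolute sum at most $|\bar G_n|^{1/2}\|x\|_2$. By (\ref{small}) the remaining triples therefore contribute an element of norm at most
$$q^{-1/2}|\bar G_n|^{3/2}\|e\|_2^2\|b\|_2\leq\|e\|_2^2\|b\|_2/n.$$
This proves the lemma, and with it Lemma \ref{key}.
\end{pf}

The finite simple groups of growing order, which give \ref{key}(2), prevent us from prescribing the type of the UHF algebra. We leave open whether the CAR algebra, the Jiang--Su algebra or a Cuntz algebra has a prime automorphism. We also do not know whether a UHF algebra carries a flow without invariant $C^*$-subalgebras. Such a flow could not be approximately inner: it would then have a ground state \cite{PS}, hence a pure one, and the hereditary kernel of that state would be invariant.

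\end{document}
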